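\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sJ}{{\mathsf J}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Dimension of the singular spectrum]{The singular spectrum of finitely differentiable quasi-periodic Schr\"odinger operators at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

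\begin{abstract}
We prove that for almost every frequency and every potential in $C^k(\T,\R)$, $k>1$, the singular part of the spectral measure of the quasi-periodic Schr\"odinger operator is carried, for almost every phase, by a set of Hausdorff dimension at most $1/k$. No smallness is assumed. For a smooth potential the spectral measure is thus the sum of an absolutely continuous measure and a zero-dimensional one. The proof rests on a global reducibility theorem: for typical frequency and rotation number, a $C^k$ Schr\"odinger cocycle whose iterates are $O(m^s)$ for some $s<k-1$ is conjugate to a constant rotation.
\end{abstract}

\maketitle

\section{Introduction}

We study the one-frequency Schr\"odinger operator on $\ell^2(\Z)$,
\begin{equation}\label{op}
(H_{V,\alpha,\theta}u)_j=u_{j+1}+u_{j-1}+V(\theta+j\alpha)u_j ,
\end{equation}
with phase $\theta\in\T=\R/\Z$, irrational frequency $\alpha\in(0,1)$ and potential $V\in C^k(\T,\R)$. Here $k>1$ is a real number, and $C^k$ is the H\"older class when $k$ is not an integer. We write $\Sigma$ for the spectrum, $L$ for the Lyapunov exponent, $N$ for the integrated density of states, and $\mu_\theta$ for the average of the spectral measures of $\delta_0$ and $\delta_1$.

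Absolutely continuous spectrum describes a metal and point spectrum an insulator. Between them lie singular measures of fractional dimension, which are associated with anomalous transport. Cai \cite{Cai} showed that only the metallic behavior occurs when the frequency is Diophantine and $V$ is small in $C^k$, with $k$ large. For a potential that is not small, the available description of the whole spectrum is Avila's global theory \cite{Av1,Av2}, which requires analyticity. Our aim is to find out what finite differentiability alone says about the spectral measure of an \emph{arbitrary} potential.

Let $p_n/q_n$ be the convergents of $\alpha$ and $\alpha_n$ its iterates under the Gauss map. Put $\Psi(m)=(1+|m|)\ln^2(2+|m|)$ and
$$
\DC(\gamma)=\{\alpha:\ \|m\alpha\|_\T\geq\gamma/\Psi(m)\ \text{ for all } m\in\Z\setminus\{0\}\}.
$$
Denote by $\mathcal A$ the set of $\alpha$ such that
\begin{itemize}
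\item[(A1)] $\limsup_{n} q_{n+1}/(q_n\ln q_n)=\infty$;
\item[(A2)] for some $\gamma>0$, $\alpha_n\in\DC(\gamma)$ for infinitely many $n$.
\end{itemize}
The set $\mathcal A$ has full Lebesgue measure, by Khinchin's theorem and the ergodicity of the Gauss map. Here is the main result.

\begin{Theorem}\label{main}
Let $\alpha\in\mathcal A$, $k>1$ and $V\in C^k(\T,\R)$. For almost every $\theta$, the singular part of $\mu_\theta$ is carried by a set of Hausdorff dimension at most $1/k$. In particular, if $V\in C^\infty(\T,\R)$, it is carried by a set of Hausdorff dimension zero.
\end{Theorem}

A little continuity of the spectral measure therefore forces absolute continuity.

\begin{Corollary}\label{cor}
Let $\alpha\in\mathcal A$, $k>1$, $V\in C^k(\T,\R)$ and $\beta>1/k$. The following hold for almost every $\theta$.
\begin{enumerate}
\item If $I$ is an open interval, $L=0$ on $\Sigma\cap I$ and $N$ is $\beta$-H\"older on $I$, then $H_{V,\alpha,\theta}$ has purely absolutely continuous spectrum in $I$.
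\item Every $\varphi\in\ell^2(\Z)$ with $\frac1T\int_0^T|\langle\varphi,e^{-itH_{V,\alpha,\theta}}\varphi\rangle|^2dt=O(T^{-\beta})$ belongs to the absolutely continuous subspace.
\end{enumerate}
\end{Corollary}

\begin{Remark}
For the small potentials of \cite{CCYZ,Cai}, the hypotheses of $(1)$ hold with $I=\R$ and $\beta=1/2$. The corollary shows that these two properties suffice, whatever the size of $V$. On the other hand, \cite{Cai} covers all phases and several frequencies, and we do not. We do not know whether the bound $1/k$ is attained.
\end{Remark}

Let us compare with earlier work. For small analytic potentials, absolutely continuous spectrum was found by Dinaburg--Sinai \cite{DS}, and Eliasson \cite{El} proved that there is no other spectrum. The local theory in finite smoothness is developed in \cite{Ch,CCYZ,CG,Cai}. Without smallness, Avila--Krikorian \cite{AK} proved for smooth potentials and almost every frequency that at \emph{Lebesgue} almost every energy the cocycle is reducible or has positive exponent. Extensions to other frequencies, with conjugacy to rotations in place of reducibility, are in \cite{FK,AFK,AF}. These theorems start from Kotani theory. They discard a Lebesgue null set of energies, and with it the whole singular spectrum. On $\{L>0\}$ the spectral measure is known to be zero-dimensional \cite{JL2,Si}. What Theorem \ref{main} adds is control of the singular spectrum on $\{L=0\}$.

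For analytic $V$ this is the part of the spectrum that Avila calls critical. It is absent for typical analytic potentials \cite{Av1}, while Theorem \ref{main} applies to every potential. The best studied example is the critical almost Mathieu operator, $V=2\cos2\pi\theta$. Its spectrum has dimension at most $1/2$ \cite{JK}, dimension zero for a generic set of frequencies \cite{LS}, and positive dimension for almost every frequency \cite{QW}. So the zero-dimensionality in Theorem \ref{main} cannot be deduced from the size of the spectrum. It also depends on regularity: for Sturmian potentials at large coupling and almost every frequency, the density of states is singular and has positive dimension \cite{CQ}.

We now turn to the dynamical statement. Let
$$
\sS(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad A(\theta)=\sS(E-V(\theta)),\qquad A_m(\theta)=\prod_{j=m-1}^{0}A(\theta+j\alpha),
$$
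and let $\varrho(E)=1-N(E)$ be the rotation number of the cocycle $(\alpha,A)$ on the projective line.

\begin{Theorem}\label{red}
For each $\alpha\in\mathcal A$ there is a set $\mathcal R_\alpha\subset[0,1]$ of full Lebesgue measure such that, for $k>1$, $V\in C^k(\T,\R)$ and $E\in\R$ with $\varrho(E)\in\mathcal R_\alpha$, the following are equivalent:
\begin{enumerate}
\item $L(E+i\eta)=O(\eta^\beta)$ as $\eta\to0^+$, for some $\beta>1/k$;
\item $\sup_\theta\|A_m(\theta)\|=O(m^s)$ as $m\to\infty$, for some $s<k-1$;
\item $(\alpha,A)$ is $C^{k,k'}$ reducible to a rotation for every $0\leq k'<k-1$.
\end{enumerate}
\end{Theorem}

The substance is (1)$\Rightarrow$(3), which takes three steps. First we attach to the $C^k$ cocycle a finite number $\omega\geq0$ that replaces Avila's acceleration. To do so we let an arbitrary bounded perturbation act on the analytic approximations of $V$. The resulting growth rate is jointly convex in the imaginary part of the phase and in the logarithm of the size of the perturbation, and this lets us pass from one approximation to the next. Second, we magnify the phase by $q_n$ at the times given by (A1). The trace of the renormalized cocycle converges to an entire function. If $\omega>0$, this function must be $2\cos(\omega x+c)$, which a typical rotation number does not allow. Hence $\omega=0$. Third, $\omega=0$ makes the renormalizations at the times given by (A2) approach constant rotations, and a local KAM theorem applies.

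Several ideas are borrowed. Complexifying the phase is due to Herman \cite{He} and Avila \cite{Av1}. Zeros of Dirichlet determinants were studied by Goldstein--Schlag \cite{GS} and related to the acceleration by Han--Schlag \cite{HaS}. The semiclassical role of large partial quotients is familiar from Helffer--Sj\"ostrand \cite{HeS}. The renormalization formalism is that of Krikorian \cite{Kr} and Avila--Krikorian \cite{AK}. As in \cite{CCYZ,Cai}, finite smoothness is handled by analytic approximation.

\section{Preliminaries}

We write $\|\cdot\|_k$ for the $C^k$ norm, $\|\cdot\|_{L^1}$ for the norm of $L^1(\T)$, and $|f|_h=\sup_{|\Im z|\leq h}\|f(z)\|$. The matrix $R_\phi$ is the rotation by the angle $\pi\phi$, and $\sJ=\sS(0)$.

\subsection{Conjugation and reducibility}
A cocycle $(\alpha,G)$ with $G\in C^k(\T,SL(2,\R))$ is \emph{$C^{k,k'}$ reducible to a rotation} if $Z(\theta+\alpha)G(\theta)Z(\theta)^{-1}=R_\phi$ for some $Z\in C^{k'}(\T,SL(2,\R))$ and some constant $\phi$.

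\subsection{Analytic approximation}
By Jackson's theorem, a real $f\in C^k$ has real trigonometric approximants $f_j$ of degree at most $2^j$ with
\begin{equation}\label{jack}
\|f-f_j\|_0\leq C2^{-jk}\|f\|_k,\qquad j\geq0.
\end{equation}
A trigonometric polynomial $P$ of degree at most $d$, $d\geq1$, satisfies Bernstein's inequalities $|P|_h\leq e^{2\pi dh}\|P\|_0$ and $\|P\|_k\leq Cd^k\|P\|_0$. In particular $\|f_j\|_k\leq C(j+1)\|f\|_k$.

\subsection{Rotation number and density of states}
For the standard facts in this subsection see \cite{He,DF}. Identify the line of angle $\pi s$ with $s\in\R/\Z$. If $G:\T\to SL(2,\R)$ is continuous and homotopic to a constant, its projective action lifts to a continuous $1$-periodic family $\tilde G(\theta)$ of homeomorphisms of $\R$. For irrational $\alpha$ the iterates satisfy $(\tilde G_m(\theta)s-s)/m\to\xi$ uniformly. We call $\xi$ the translation number of the lift, and $\xi \bmod 1$ the \emph{rotation number}. It is invariant under conjugacies homotopic to a constant. For $G=R_\phi e^{c\sJ+F}$ with $c$ and $F$ small, it equals $\phi+c/\pi+O(\|F\|_0)$.

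We lift $\sS(a)$ continuously in $a\in\R$, so that $\sS(0)$ lifts to $s\mapsto s+1/2$. The translation number of the Schr\"odinger cocycle is then $\varrho(E)=1-N(E)$.

The function $N$ is continuous, and $dN=\int\mu_\theta\,d\theta$. The Thouless formula gives
\begin{equation}\label{thou}
L(E+i\eta)=L(E)+\frac12\int\ln\Big(1+\frac{\eta^2}{(E-E')^2}\Big)dN(E').
\end{equation}
For $\Im z>0$, let $\psi\neq0$ be the solution of $H_{V,\alpha,\theta}\psi=z\psi$ that is square summable at $+\infty$, and put $I_m=\Im z\sum_{j\geq m}|\psi_j|^2$. Then $I_m=|\Im(\psi_m\overline{\psi_{m-1}})|$, and
\begin{equation}\label{weyl}
\int_\T\ln|\psi_0/\psi_m|\,d\theta=mL(z),\qquad\int_\T\ln(I_0/I_m)\,d\theta=2mL(z).
\end{equation}

\subsection{Continued fractions}
Put $b_n=q_n\alpha-p_n$. Then $\frac12<q_{n+1}|b_n|<1$ and $\alpha_n=-b_n/b_{n-1}$. Let
$$
\DC_\alpha(\gamma)=\{\xi:\ \|\xi-m\alpha\|_\T\geq\gamma/\Psi(m)\ \text{ for all }m\in\Z\}.
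$$
For $\alpha\in\mathcal A$, fix an infinite set $\mathcal J$ of indices along which $q_{n+1}/(q_n\ln q_n)\to\infty$, and an infinite set $\mathcal D$ of indices as in (A2). We define $\mathcal R_\alpha$ as the set of $\varrho\in[0,1]$ such that
\begin{itemize}
\item[(R1)] along a subsequence of $\mathcal J$, $q_n\varrho$ converges modulo $1$ to an irrational number;
\item[(R2)] for some $\gamma>0$ and infinitely many $n\in\mathcal D$,
$$
\|q_n\varrho\|_\T\geq\gamma,\qquad \xi_n:=q_n\varrho+\alpha_n\{q_{n-1}\varrho\}\in\DC_{\alpha_n}(\gamma).
$$
\end{itemize}
Here $\{\cdot\}$ is the fractional part. Almost every $\varrho$ satisfies (R1), by Weyl's equidistribution theorem. The map $\varrho\mapsto\xi_n$ is affine on $q_{n-1}$ equal intervals, and each of them covers $\T$ at least once. It thus sends Lebesgue measure to a measure on $\T$ of density at most $2$. Since $\sum1/\Psi(m)<\infty$, the condition in (R2) fails for a given $n$ on a set of measure at most $C\gamma$. The same bound holds for the set where it fails for all large $n\in\mathcal D$. Letting $\gamma\to0$, we see that $\mathcal R_\alpha$ has full measure.

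For $q=q_n$ and $f\in L^1(\T)$, put $\cM f(\theta)=\int_0^1f(\theta+x/q)\,dx$. We have $\int f=\frac1q\sum_{j=1}^q\cM f(\theta+jp_n/q)$, and $|j\alpha-jp_n/q|\leq|b_n|$ for $j\leq q$. Therefore
\begin{equation}\label{aver}
\Big\|\cM f-\int f\Big\|_{L^1}\leq\frac1q\sum_{j=1}^q\|f(\cdot+j\alpha)-f\|_{L^1}+|b_n|\min\{2q\|f\|_{L^1},\operatorname{Var}f\},
\end{equation}
where $\operatorname{Var}$ is the essential variation.

\subsection{Subharmonic functions}
We use the following standard consequence of the Riesz representation and Harnack's inequality. If $\phi$ is subharmonic on $\{|c|<4\}$, $\phi\leq a$ and $\phi(i)\geq-a$, then
\begin{equation}\label{riesz}
\int_0^1|\phi(c)|\,dc\leq Ca.
\end{equation}

\begin{Lemma}\label{sub}
Let $\phi\not\equiv-\infty$ be $1$-periodic and subharmonic on $\{|\Im z|<y_*\}$, $y_*\leq1$, and put
$$
[\phi]=y_*^{-2}\int_{-y_*}^{y_*}\int_\T|\phi(\theta+iy)|\,d\theta\,dy .
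$$
The Riesz mass of $\phi$ on $\T$ is at most $C[\phi]$. For $0<\delta\leq y_*/10$ and $\lambda>0$,
$$
\Big|\Big\{\theta\in\T:\ \sup_{|z|\leq\delta}\phi(\theta+z)>\phi(\theta)+\lambda\Big\}\Big|\leq C\delta[\phi]/\lambda .
$$
\end{Lemma}

\begin{proof}
Cover $\T$ by intervals of length $y_*/4$ with bounded overlap, and rescale by $y_*$. It suffices to consider $\phi$ on the unit disc, with $L^1$ norm $M$, and to prove the bounds $CM$ and $C\delta M/\lambda$ on $[-\frac18,\frac18]$.

On $\{|z|<\frac12\}$ we have $\phi(z)=\int\ln|z-\zeta|\,d\nu(\zeta)+\phi_0(z)$, where $\nu$ has mass at most $CM$ and $\phi_0$ is harmonic with $|\nabla\phi_0|\leq CM$ on $\{|z|\leq\frac14\}$. This gives the first bound.

Put $\zeta^*=\Re\zeta-i|\Im\zeta|-2i\delta$, and define $\phi^*$ by replacing $\ln|z-\zeta|$ with $\ln|z-\zeta^*|$. Then $\phi\leq\phi^*$ when $|\Im z|\leq\delta$. Since $\int_\R\ln\frac{|\theta-\zeta^*|}{|\theta-\zeta|}\,d\theta=2\pi\delta$, the integral of $\phi^*-\phi$ over $[-\frac18,\frac18]$ is at most $C\delta M$. The function $F(z)=\int(z-\zeta^*)^{-1}d\nu(\zeta)$ maps $\{\Im z>-2\delta\}$ into the closed lower half-plane. By the Schwarz lemma, $|F(\theta+z)|\leq3|F(\theta)|$ for $|z|\leq\delta$. Hence
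$$
\phi(\theta+z)-\phi(\theta)\leq(\phi^*-\phi)(\theta)+3\delta|F(\theta)|+C\delta M .
$$
Apply Markov's inequality to the first and third terms. For the second, use Kolmogorov's weak type estimate $|\{\theta:|F(\theta)|>s\}|\leq CM/s$.
\end{proof}

\section{Dynamical estimates: global reducibility}

In this section we prove Theorem \ref{red}. Until the last paragraph we fix $\alpha\in\mathcal A$, $V\in C^k(\T,\R)$ and $E\in\R$ such that $\varrho=\varrho(E)\in\mathcal R_\alpha$ and
\begin{equation}\label{H}
L(E+i\eta)\leq C\eta^\beta\quad(0<\eta\leq1),\qquad k\beta>1 .
\end{equation}
Constants may depend on these data.

\subsection{Notations}
Let $U$ be a real continuous function on $\T$. When $U$ is a trigonometric polynomial we allow complex $\theta$. For a complex sequence $W=(W_j)$, put
$$
A_m^{U,W}(\theta)=\prod_{j=m-1}^0\sS\big(E-U(\theta+j\alpha)-W_j\big),\qquad A_m^U=A_m^{U,0},
$$
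and define
$$
\Phi_m^U(\theta,\eta)=\max_{\|W\|_\infty\leq\eta}\ln\|A_m^{U,W}(\theta)\|,\qquad\Lambda_m^U(y,\eta)=\int_\T\Phi_m^U(\theta+iy,\eta)\,d\theta .
$$
These quantities are nonnegative and increase with $\eta$. Moreover $\Lambda_m^U$ is even in $y$ and subadditive in $m$. For a trigonometric polynomial $U$, the function $(\theta,\zeta)\mapsto\Phi_m^U(\theta,|e^\zeta|)$ is continuous and plurisubharmonic. Its mean over $\Re\theta$ depends only on $(\Im\theta,\Re\zeta)$, so
\begin{equation}\label{conv}
\Lambda_m^U(y,\eta)\ \text{ is a convex function of }(y,\ln\eta).
\end{equation}
A unimodular $2\times2$ matrix and its inverse have the same norm, whence
\begin{equation}\label{inv}
|\Phi_m^U(\theta+j\alpha,\eta)-\Phi_m^U(\theta,\eta)|\leq\Phi_j^U(\theta,\eta)+\Phi_j^U(\theta+m\alpha,\eta).
\end{equation}

Let $w_m(\theta)$ be the solution of $H_{U,\alpha,\theta}w=Ew$ with $w_0=0$ and $w_1=1$. For $m\geq1$ we have $w_m=\det(E-H_{[1,m-1]})$, where $H_I$ is the restriction of $H_{U,\alpha,\theta}$ to $I$. Also $-w_m$ is the upper right entry of $A^U_m$.

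For real $\theta$, let $\cN_m(\theta)$ be the number of eigenvalues of $H_{[1,m-1]}$ that are larger than $E$. If $w_m\neq0$, its sign is $(-1)^{\cN_m}$. Interlacing gives
\begin{equation}\label{inter}
\cN_{m+j}(\theta)-\cN_m(\theta)-\cN_j(\theta+m\alpha)\in\{0,1\}.
\end{equation}
Consequently $|\int\cN_m-m\varrho_U|\leq1$, where $\varrho_U$ is the rotation number for the potential $U$. Since the eigenvalues are simple, $\cN_m$ jumps only at zeros of $w_m$, and by at most one.

\subsection{Acceleration in finite smoothness}

\begin{Lemma}\label{real}
For $m\geq1$ and $0<\eta\leq\frac12$, we have $\Lambda_m^V(0,\eta)\leq C(m\eta^\beta+|\ln\eta|)$.
\end{Lemma}

\begin{proof}
Take $U=V$. Up to sign, each nonzero entry of $A_m^{V,W}$ is $P=\det(E-H_I-W)$ for an interval $I$ with $|I|\leq m$. We may assume $I\neq\emptyset$. Put $z=E+2i\eta$ and
$$
f(\lambda)=\ln|\det(z-H_I-\lambda W)|+\ln(2/\eta),\qquad|\lambda|\leq3/2 .
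$$
The matrix $z-H_I-\lambda W$ has imaginary part at least $\eta/2$, so its inverse has norm at most $2/\eta$. A corner entry of the inverse is $\pm1/\det$. Thus $f$ is harmonic and nonnegative, and Harnack's inequality gives $f(1)\leq5f(0)$. The eigenvalues of $H_I+W$ have imaginary part at most $\eta$, so they are at least as close to $E$ as to $z$. Hence $\ln^+|P|\leq f(1)\leq5f(0)$, a bound that does not involve $W$.

The diagonal entries of $(H_{[1,\infty)}-z)^{-1}$ are $-\det(z-H_{[1,j-1]})\psi_j/\psi_0$, and they are bounded by $1/\Im z$. By \eqref{weyl}, $\int f(0)\,d\theta\leq(m+1)L(z)+2|\ln\eta|$. Sum over the four entries and use \eqref{H}.
\end{proof}

Let $V_j$ be the approximants \eqref{jack} of $V$, so that $\|V-V_j\|_0\leq\eps_j:=C_V2^{-jk}$ with $C_V>0$. Put $K=2e^{2\pi}$ and fix $\sigma$ with $1/(k\beta)<\sigma<1$. To a large integer $q$ we attach
$$
j_*=\lfloor\sigma\log_2q\rfloor,\quad y_*=2^{-j_*-1},\quad\eps=\eps_{j_*},\quad\eta=3K\eps,\quad U=V_{j_*}+c,
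$$
where $c\in[0,\eps]$ will be chosen later. Note that
\begin{equation}\label{scales}
q\eps^\beta\to0,\qquad\ln q=o(qy_*),\qquad|\ln\eps|\leq C\ln q .
\end{equation}
From now on $w_m$ and $\cN_m$ refer to this $U$, and we write $\Phi_m(\theta)=\Phi_m^U(\theta,\eta)$ and $\Lambda_m(y)=\Lambda_m^U(y,\eta)$.

\begin{Proposition}\label{acc}
There is $\omega\in[0,\infty)$ such that, as $q\to\infty$, uniformly in $m\geq1$ and in $c$,
\begin{align}
\Lambda_m(y)&\leq(\omega+o(1))m|y|+o(m/q)+C\ln q&&\text{for all }|y|\leq y_*,\label{up}\\
\Lambda_m(y/q)&\geq(\omega y-o(1))\,m/q&&\text{for each fixed }y\geq0.\label{low}
\end{align}
\end{Proposition}

\begin{proof}
Let $F_j(m)=\Lambda_m^{V_j}(2^{-j},K\eps_j)$ and $\ell_j=\lim_mF_j(m)/m=\inf_mF_j(m)/m$. Bernstein's inequality gives $|V_{j+1}-V_j|_{2^{-j-1}}\leq K\eps_j$. For large $j$, \eqref{conv} and Lemma \ref{real} yield
\begin{align*}
F_{j+1}(m)\leq\Lambda_m^{V_j}(2^{-j-1},2K\eps_j)&\leq\tfrac12F_j(m)+\tfrac12\Lambda_m^{V_j}(0,4K\eps_j)\\
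&\leq\tfrac12F_j(m)+C(m2^{-jk\beta}+j).
\end{align*}
Summing, we get for large $i$ and $j>i$
\begin{equation}\label{tele}
2^jF_j(m)\leq2^iF_i(m)+Cm2^{-i(k\beta-1)}+Cj2^j .
\end{equation}
Thus $2^j\ell_j\leq2^i\ell_i+C2^{-i(k\beta-1)}$, and the finite limit
$$
\omega=\lim_{j\to\infty}2^j\ell_j
$$
exists. Given $\delta>0$, fix a large $i$. Then $2^iF_i(m)\leq(\omega+\delta)m+C_\delta$ for all $m$. By \eqref{tele}, $F_j(m)\leq2^{-j}(\omega+2\delta)m+Cj$ for all $m$ and all $j\geq j(\delta)$, with $C$ independent of $\delta$.

Let $0\leq y\leq y_*$ and $s=2^{j_*}y\leq\frac12$. Since $16^{1-s}\geq4$, \eqref{conv} gives
$$
\Lambda_m(y)\leq\Lambda_m^{V_{j_*}}(y,4K\eps)\leq sF_{j_*}(m)+\Lambda_m^{V_{j_*}}(0,16K\eps).
$$
Now \eqref{up} follows from Lemma \ref{real} and \eqref{scales}.

The function $\lambda(y)=\lim_m\Lambda_m(y)/m=\inf_m\Lambda_m(y)/m$ is convex, and $\lambda(0)=o(1/q)$ by \eqref{up}. For $j\geq j_*$ we have $|V_j-U|_{2^{-j}}+K\eps_j\leq\eta$, so $\lambda(2^{-j})\geq\ell_j$. Given $y>0$, choose $j$ with $s=2^jy/q\in[1,2)$. For large $q$ we have $j\geq j_*$, and
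$$
\lambda(y/q)\geq s\lambda(2^{-j})-(s-1)\lambda(0)\geq(y/q)2^j\ell_j-o(1/q).
$$
This proves \eqref{low}.
\end{proof}

\subsection{Dirichlet coordinates}
We describe a solution $u$ of $H_{U,\alpha,\theta}u=Eu$ by $(u_q,u_0)$ instead of $(u_0,u_{-1})$. The change of coordinates is
$$
B(\theta)=\begin{pmatrix}(E-U(\theta))w_q(\theta)-w_{q-1}(\theta+\alpha)&-w_q(\theta)\\1&0\end{pmatrix},\qquad\det B=w_q .
$$
Where $w_q\neq0$, we have for $0\leq j\leq q$
\begin{equation}\label{interp}
u_j=v_j(\theta)\binom{u_q}{u_0},\qquad v_j(\theta)=\frac{\big(w_j(\theta),\ w_{q-j}(\theta+j\alpha)\big)}{w_q(\theta)} .
\end{equation}
The same formula on $[0,2q]$ reads $w_{2q}(\theta)u_q=w_q(\theta)u_{2q}+w_q(\theta+q\alpha)u_0$. Therefore
\begin{equation}\label{comp}
T(\theta):=B(\theta+q\alpha)A_q^U(\theta)B(\theta)^{-1}=\begin{pmatrix}\dfrac{w_{2q}(\theta)}{w_q(\theta)}&-\dfrac{w_q(\theta+q\alpha)}{w_q(\theta)}\\[8pt]1&0\end{pmatrix}.
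\end{equation}
Put $Q_j=w_qv_j^Tv_j$. From $\sS(a-W_j)=\sS(a)(Id+W_j\sJ e_1e_1^T)$ and the identity $M\sJ M^T=(\det M)\sJ$, we obtain for $1\leq m\leq q$
\begin{equation}\label{pert}
A_m^{U,W}=A_m^U\,B^{-1}\Big(\prod_{j=m-1}^0(Id+W_j\sJ Q_j)\Big)B .
\end{equation}
The size of these factors is measured by
$$
\sum_{j=0}^{q-1}\|Q_j\|=\frac{\Xi}{|w_q|},\qquad\Xi(\theta):=\sum_{j=0}^{q-1}\big(|w_j(\theta)|^2+|w_{q-j}(\theta+j\alpha)|^2\big).
$$
The function $\ln\Xi$ is subharmonic, and $\|B\|\leq C\,\Xi^{1/2}$ on $\{|\Im\theta|\leq y_*\}$.

\begin{Lemma}\label{xi}
For all complex $\theta$, we have $1\leq\Xi(\theta)\leq2q\eta^{-4}e^{2\Phi_q(\theta)}$.
\end{Lemma}

\begin{proof}
The lower bound holds since $w_1=1$. For $0\leq j<q$, consider the row $\mathbf r_j=e_1^TA_j^U(\theta)$ and the column $\mathbf c_j=A^U_{q-j-1}(\theta+(j+1)\alpha)e_1$. They contain the entries $-w_j(\theta)$ and $w_{q-j}(\theta+j\alpha)$ respectively. At $W=0$,
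$$
\partial_{W_j}A_q^{U,W}=-\mathbf c_j\mathbf r_j,\qquad\partial_{W_j}\partial_{W_{j+1}}A_q^{U,W}=\mathbf c_{j+1}\mathbf r_j .
$$
By Cauchy's estimates, $\|\mathbf c_j\|\|\mathbf r_j\|$ and $\|\mathbf c_{j+1}\|\|\mathbf r_j\|$ are at most $\eta^{-2}e^{\Phi_q}$. Two consecutive columns, or two consecutive rows, have determinant $\pm1$, so one of the two has norm at least $1$. Also $\|\mathbf r_0\|=\|\mathbf c_{q-1}\|=1$. Hence every $\mathbf r_j$ and every $\mathbf c_j$ has norm at most $\eta^{-2}e^{\Phi_q}$.
\end{proof}

For real $\theta$, let $D_m(\theta)\geq0$ be the square root of the determinant of the quadratic form $(u_0,u_{-1})\mapsto\sum_{0\leq j<m}u_j^2$. The next lemma is a variant of the Jitomirskaya--Last inequality \cite{JL1}.

\begin{Lemma}\label{gram}
As $q\to\infty$, $\int_\T\min\{1,\eta D_{2q}\}\,d\theta\to0$.
\end{Lemma}

\begin{proof}
By the Cauchy--Binet formula, $D_m^2=\sum_{0\leq l<j<m}w_{j-l}(\theta+l\alpha)^2$. Thus $D_2=1$, and the difference equation gives $D_{m+1}\leq CD_m$ for $m\geq2$.

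Let $\psi$ and $I_m$ be as in \eqref{weyl}, for the potential $U$ and $z=E+i\eta$. Let $u$ be the solution at energy $E$ with the same values as $\psi$ at $0$ and $-1$. Then
$$
\psi_j=u_j+i\eta\sum_{0\leq l<j}w_{j-l}(\theta+l\alpha)\psi_l ,
$$
so $\|u\|\leq(1+\eta D_m)\|\psi\|$ in $\ell^2([0,m-1])$. We have $\eta\|\psi\|^2=I_0-I_m$. The Wronskian of $\Re u$ and $\Im u$ is $\pm I_0$, so $\|u\|^2\geq2D_mI_0$. With $x_m=\eta D_m$, this gives
$$
\frac{2x_m}{(1+x_m)^2}\leq1-\frac{I_m}{I_0}\leq\ln\frac{I_0}{I_{2q}},\qquad2\leq m\leq2q .
$$
If $x_{2q}\leq1$, use this with $m=2q$. Otherwise use it with the first $m$ for which $x_m>1$, noting that then $x_m\leq C$. In both cases $\min\{1,x_{2q}\}\leq C\ln(I_0/I_{2q})$. By \eqref{weyl}, the integral of $\ln(I_0/I_{2q})$ is at most $4q\lim_m\Lambda_m(0)/m$, which tends to zero by \eqref{up}.
\end{proof}

\subsection{The scaling limit}
From now on $q=q_n$ and $q'=q_{n-1}$. We let $n\to\infty$ in one of two ways, and pass to subsequences freely.

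\smallskip
\noindent\textbf{Case I:} $n$ runs through a sequence given by (R1). We choose integers $\tau=\tau_n$ with $\tau/\ln q\to\infty$ and $\tau q/q_{n+1}\to0$.

\noindent\textbf{Case II:} $\omega=0$, and $n$ runs through a sequence given by (R2).
\smallskip

We first fix $c$. For real $\theta$, $w_m(\theta)$ is a polynomial in $c$. At $c=i\eps$ its modulus is at least $\eps$, by the corner entry bound used in Lemma \ref{real}. For $|c|\leq4\eps$ we have $\ln|w_m|\leq\Phi_m^V(\theta,5\eps)$. Put $\lambda_m=\int_\T\ln^-|w_m|\,d\theta$. By \eqref{riesz} and Lemma \ref{real}, the mean of $\lambda_m$ over $c\in[0,\eps]$ is at most $C(1+m/q)\ln q$. So we can choose $c$ with
\begin{equation}\label{choice}
\sum_{r\geq1}2^{-r}\lambda_{rq}+\lambda_{q'}+\lambda_{q-q'}+\frac1q\sum_{j=1}^q\lambda_j\leq C\ln q .
\end{equation}

Given a point $\theta_*\in\T$, we write $f[x]=f(\theta_*+x/q)$.

\begin{Lemma}\label{base}
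In each of the two cases, one can choose $\theta_*=\theta_*(n)$ with the following properties for large $n$.
\begin{itemize}
\item[(a)] Let $\phi$ be $\ln\Xi$, $\ln|w_{q'}|$, $\ln|w_{q-q'}|$ or $\ln|w_{rq}|$ with $r\geq1$ fixed. For each $X$, $\sup_{x\in\C,|x|\leq X}\phi[x]-\phi[0]$ stays bounded. In Case II it tends to zero.
\item[(b)] $\Xi[0]\leq q^C$ and $|w_q[0]|\geq q^{-C}$.
\item[(c)] $\int_0^1\min\{1,\eta D_{2q}[x]\}\,dx\to0$.
\item[(d)] For each $X$ there is $C_X$ such that, for every $r\in\{4,4^2,\dots\}$,
$$
\limsup_n\int_{-X}^X\big|\cM\cN_{rq}[x]-rq\varrho\big|\,dx\leq C_X\sqrt r .
$$
In Case II, also $\cM\cN_{q'}[0]=q'\varrho+O(1)$.
\item[(e)] In Case I, $\frac1\tau\int_x^{x+1}\Phi_{\tau q}[s+iy]\,ds\to\omega y$ for all rational $x$ and rational $y\geq0$.
\end{itemize}
\end{Lemma}

\begin{proof}
These are countably many requirements. By a diagonal argument, it is enough to fix the constants so that the upper limits of the measures of the exceptional sets have sum less than $1$.

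For (a), the mean of $\ln|w_m(\cdot+iy)|$ is even and convex in $y$, so it is at least $-\lambda_m$. Hence $\|\ln|w_m(\cdot+iy)|\|_{L^1}\leq2\Lambda_m(y)+\lambda_m$. By \eqref{scales}, \eqref{up}, \eqref{choice} and Lemma \ref{xi}, each $\phi$ in (a) satisfies
\begin{equation}\label{mass}
[\phi]\leq C_r(\omega+o(1))q ,
\end{equation}
and the same bound holds for $\frac1q\sum_{j\leq q}[\ln|w_j|]$. Lemma \ref{sub} shows that the quantity in (a) exceeds $\lambda$ on a set of measure at most $C_rX(\omega+o(1))/\lambda$. This handles (a).

Property (b) follows from Markov's inequality, since $\int\ln\Xi+\lambda_q\leq C\ln q$. Property (c) follows from Lemma \ref{gram}.

For (d), let $\nu_j$ be the number of zeros of $w_j$ on $\T$. Then $\operatorname{Var}\cN_j\leq\nu_j\leq C[\ln|w_j|]$. By \eqref{inter},
$$
\|\cN_m(\cdot+j\alpha)-\cN_m\|_{L^1}\leq1+\|\cN_j(\cdot+m\alpha)-\cN_j\|_{L^1}\leq1+\|m\alpha\|_\T\,\nu_j .
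$$
Also $|\varrho_U-\varrho|\leq N(E+2\eps)-N(E-2\eps)=o(1/q)$, by \eqref{thou}, \eqref{H} and \eqref{scales}. So \eqref{aver} gives
$$
\|\cM\cN_m-m\varrho\|_{L^1}\leq2+\frac{\|m\alpha\|_\T}{q}\sum_{j=1}^q\nu_j+|b_n|\nu_m+o(m/q).
$$
In both cases $(\omega+o(1))q|b_n|\to0$. By \eqref{mass}, the right side is therefore $2+o(1)$ for $m=rq$. In Case II the same is true for $m=q'$. Now (d) follows from Markov's inequality, because $\sum r^{-1/2}$ converges over the powers of $4$.

For (e), apply \eqref{aver} to $f=\Phi_{\tau q}(\cdot+iy/q)$. By Proposition \ref{acc}, $\int f=\tau(\omega y+o(1))$. By \eqref{inv} and \eqref{up}, the right side of \eqref{aver} is $O(\ln q)+O(q|b_n|\tau)=o(\tau)$. Thus $\cM f/\tau\to\omega y$ in $L^1(\T)$, which handles (e).
\end{proof}

By (a) we may assume that $w_m[x]/w_m[0]$ converges locally uniformly on $\C$ for $m=q',q-q',q,2q,\dots$. The limits are entire and equal $1$ at the origin. In Case II they are bounded, hence identically $1$. Let $g$ be the limit for $m=q$, and let $\cZ$ be its zero set.

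In the variable $x$, translation by $q\alpha$ becomes translation by $h=qb_n$. We have $|h|<1$, and $\tau h\to0$ in Case I. In both cases $w_q[x+h]/w_q[x]\to1$ locally uniformly off $\cZ$. Put
$$
t_n(x)=w_{2q}[x]/w_q[x].
$$
We may assume that $t_n(0)$ converges in $[-\infty,\infty]$. If the limit is infinite, we say that $t$ is infinite. Otherwise $t_n$ converges to a meromorphic function $t$, and
\begin{equation}\label{Tlim}
T[x]\to\sS(t(x))\quad\text{locally uniformly on }\C\setminus\cZ .
\end{equation}
By \eqref{comp},
\begin{equation}\label{rec}
w_{(j+2)q}[x]=t_n(x+jh)\,w_{(j+1)q}[x]-\frac{w_q[x+(j+1)h]}{w_q[x+jh]}\,w_{jq}[x].
\end{equation}
Let $\Pi_r$ be the polynomial of degree $r-1$ with $\Pi_r(2\cos\vartheta)=\sin r\vartheta/\sin\vartheta$. If $t$ is finite, \eqref{rec} gives
\begin{equation}\label{cheb}
w_{rq}[x]/w_q[0]\to g(x)\,\Pi_r(t(x))
\end{equation}
locally uniformly off $\cZ$, and then on all of $\C$ by the maximum principle. So $g\,\Pi_r(t)$ is entire for every $r$. This excludes poles: \emph{if $t$ is finite, it is entire}. In Case II it is constant.

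Next we relate $t$ to the rotation number. Let $t$ be finite, and let $x\in\R\setminus\cZ$ satisfy $\Pi_j(t(x))\neq0$ for $1\leq j\leq r$. For large $n$, the integer $l=\cN_q[x+jh]$ does not depend on $j\in\{0,\dots,r\}$. By \eqref{inter}, $\cN_{(j+1)q}[x]-\cN_{jq}[x]-l$ is $0$ or $1$. By parity, it is $1$ exactly when $(-1)^lw_{(j+1)q}[x]w_{jq}[x]<0$. So $\cN_{rq}[x]-rl$ is the number of sign changes of $\Pi_j((-1)^lt(x))$, $1\leq j\leq r$. It follows that, for large $n$,
\begin{equation}\label{count}
\big|\cN_{rq}[x]-r\kappa_n(x)\big|\leq1 .
\end{equation}
Here $\kappa_n(x)\in[l,l+1]$ solves $2\cos\pi\kappa_n(x)=t(x)$ if $|t(x)|\leq2$, and is an integer if $|t(x)|\geq2$. In Case II with $t$ infinite, \eqref{count} also holds with an integer $\kappa_n(x)$. Indeed, \eqref{rec} then shows that all the ratios $w_{(j+1)q}[x]/w_{jq}[x]$, $1\leq j<r$, have the sign of $t_n(0)$.

\begin{Lemma}\label{ell}
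In both cases $t$ is finite, $|t|\leq2$ on $\R$, and $t\not\equiv\pm2$. In Case I, $t$ is not of the form $2\cos(\omega'x+c')$ with $\omega'>0$ and $c'\in\R$.
\end{Lemma}

\begin{proof}
\textbf{Case II.} For fixed $r$ and large $n$, $\cN_{rq}[x]$ is constant on $[-2,2]$. If $t$ is infinite or $|t|\geq2$, then (d) and \eqref{count} give $\limsup_n\|q\varrho\|_\T\leq Cr^{-1/2}$ for arbitrarily large $r$. This contradicts (R2).

\textbf{Case I.} Suppose that $t$ is infinite, or that $|t|>2$ somewhere on $\R$. Then there are $\delta>0$ and a compact interval $I\subset\R\setminus\cZ$ such that $|t_n|\geq2+\delta$ on a neighborhood of $I$ for large $n$. Since $\tau h\to0$, induction in \eqref{rec} gives $|w_{(j+1)q}[x]|\geq(1+\delta/2)|w_{jq}[x]|$ for $x\in I$ and $j<\tau$. With (b),
$$
\Phi_{\tau q}[x]\geq(\tau-1)\ln(1+\delta/2)-C\ln q,\qquad x\in I .
$$
This contradicts (e) with $y=0$. So $t$ is finite and $|t|\leq2$ on $\R$.

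Now suppose $t(x)=2\cos(\omega'x+c')$, where either $\omega'>0$, or $\omega'=0$ and $t\equiv\pm2$. Then \eqref{count} holds for every $r$ and all real $x$ outside a countable set $\cZ'\supset\cZ\cap\R$. Put $l_n=\cN_q[0]$. The number of zeros of $w_q[\cdot]$ in a compact set stays bounded, and these zeros accumulate only on $\cZ$. After passing to a subsequence, the parity of $l_n$ is fixed and, for each $x\in\R\setminus\cZ$, $\kappa_n(x)-l_n$ is eventually equal to a number $\kappa(x)$.

Let $x<x'$ lie outside $\cZ'$. By \eqref{cheb} and Hurwitz's theorem, $|\cN_{rq}[x']-\cN_{rq}[x]|$ is eventually at most the number of zeros of $g\,\Pi_r(t)$ in $[x,x']$, counted with multiplicity. That number is at most $C(x,x')+r\omega'(x'-x)/\pi$. Dividing by $r$ and letting $r\to\infty$, we get $|\kappa(x')-\kappa(x)|\leq\omega'(x'-x)/\pi$. So $\kappa$ agrees outside $\cZ'$ with a continuous function, still called $\kappa$, which satisfies $2\cos\pi\kappa=(-1)^{l_n}t$.

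For fixed $r$, the functions $\cN_{rq}[\cdot]-rl_n$ are bounded on compact sets, uniformly in $n$. Hence (d) and \eqref{count} give
$$
\limsup_n\int_{-X}^X\Big|\int_x^{x+1}\kappa-(q\varrho-l_n)\Big|\,dx\leq\frac{C_X\sqrt r+2X}{r}.
$$
Letting $r\to\infty$, we find that $\int_x^{x+1}\kappa=\lim_n(q\varrho-l_n)$ for every $x$. Thus $\kappa$ is $1$-periodic, and its mean is irrational by (R1).

If $t\equiv\pm2$, then $\kappa$ is an integer constant, a contradiction. If $\omega'>0$, then $\kappa$ is an integer exactly on an arithmetic progression of step $\pi/\omega'$. On each complementary interval it moves linearly between two consecutive integers. Periodicity forces $M=\omega'/\pi$ to be an integer, and the mean of $\kappa$ lies in $\frac1{2M}\Z$. This is again a contradiction.
\end{proof}

Ellipticity makes perturbations of size $\eta$ negligible in Dirichlet coordinates.

\begin{Lemma}\label{small}
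In both cases, $\eta\sum_{j<q}\|Q_j[x]\|\to0$ locally uniformly on $\C\setminus\cZ$.
\end{Lemma}

\begin{proof}
Let $M_n=\Xi[0]/|w_q[0]|$. By (a), $\sum_{j<q}\|Q_j[x]\|=O(M_n)$ locally uniformly off $\cZ$. So we must show that $\eta M_n\to0$.

Put $Q=\sum_{j<q}Q_j$. We may assume that $Q[x]/M_n$ converges off $\cZ$ to a holomorphic matrix $Q_\infty(x)$. It is real, symmetric and semidefinite for real $x$, and $|\operatorname{tr}Q_\infty(0)|=1$. In Case II it is bounded and entire, hence constant. So in both cases $Q[x+h]/M_n\to Q_\infty(x)$ as well.

By (c), along a subsequence $\eta D_{2q}[x]\to0$ for almost every $x\in[0,1]$. By Lemma \ref{ell} we can choose such an $x\notin\cZ$ with $|t(x)|<2$ and $Q_\infty(x)\neq0$. Writing $\sum_{j<2q}u_j^2$ in the coordinates $(u_q,u_0)$ gives
$$
D_{2q}[x]^2=\det\Big(Q[x]+\frac{w_q[x]}{w_q[x+h]}\,T[x]^TQ[x+h]\,T[x]\Big).
$$
Hence $D_{2q}[x]^2/M_n^2\to\det(Q_\infty+\sS^TQ_\infty\sS)$, where $Q_\infty=Q_\infty(x)$ and $\sS=\sS(t(x))$. If this determinant were zero, the kernel of $Q_\infty$ would be a real line invariant under $\sS$. That is impossible because $|t(x)|<2$. So $\eta M_n=O(\eta D_{2q}[x])\to0$.
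\end{proof}

\subsection{Vanishing of the acceleration}

\begin{Proposition}\label{zero}
We have $\omega=0$.
\end{Proposition}

\begin{proof}
We work in Case I. Let $\mathcal L(x)$ be the logarithm of the spectral radius of $\sS(t(x))$. It is continuous, nonnegative and subharmonic on $\C$, and it vanishes on $\R$ by Lemma \ref{ell}.

Let $x$ lie in a compact subset of $\C\setminus\cZ$, and let $\|W\|_\infty\leq\eta$. By \eqref{pert}, \eqref{Tlim}, Lemma \ref{small} and $\tau h\to0$, the matrix
$$
B[x+\tau h]\,A_{\tau q}^{U,W}[x]\,B[x]^{-1}
$$
is a product of $\tau$ factors, each equal to $\sS(t(x))+o(1)$, uniformly in $x$ and $W$. Such a product has norm at most $e^{\tau(\mathcal L(x)+o(1))}$. If $\mathcal L(x)>0$, an invariant cone for $\sS(t(x))$ gives the lower bound $e^{\tau(\mathcal L(x)-o(1))}$. By (a) and (b), the two outer matrices and their inverses have norm at most $q^C=e^{o(\tau)}$. Since $\Phi_{\tau q}\geq0$, we conclude that
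$$
\tfrac1\tau\Phi_{\tau q}[x]\to\mathcal L(x),\qquad x\notin\cZ,
$$
with locally uniform bounds off $\cZ$. By the maximum principle these subharmonic functions are also uniformly bounded near each point of $\cZ$.

Dominated convergence in (e), and continuity, now give
$$
\int_x^{x+1}\mathcal L(s+iy)\,ds=\omega y\qquad\text{for all }x\in\R,\ y\geq0 .
$$
So $\mathcal L$ is $1$-periodic in the upper half-plane and its mean is linear in $y$. Its Riesz measure therefore vanishes there. A nonnegative harmonic function in the half-plane with zero boundary values is a multiple of $y$. Thus $\mathcal L(s+iy)=\omega y$.

Suppose $\omega>0$. In the upper half-plane, the contracting eigenvalue of $\sS(t(x))$ is then holomorphic and has modulus $e^{-\omega\Im x}$. It equals $e^{i(\omega x+c')}$ with $c'$ real, so $t(x)=2\cos(\omega x+c')$. Lemma \ref{ell} excludes this.
\end{proof}

\subsection{A $C^k$ KAM theorem}
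We need the Dinaburg--Sinai theorem \cite{DS} for all $k>1$. The proof is the classical one, with the rotation number prescribed as in \cite{He} and with R\"ussmann's estimate of the small divisors \cite{Ru}.

\begin{Proposition}\label{kam}
For $k>1$ and $\gamma>0$ there is $\epsilon>0$ with the following property. Let $\alpha'\in\DC(\gamma)$, and let $G\in C^k(\T,SL(2,\R))$ satisfy $\|G-R_\phi\|_k\leq\epsilon$ for some $\phi$. If the rotation number $\xi$ of $(\alpha',G)$ lies in $\DC_{\alpha'}(\gamma)$, then $(\alpha',G)$ is $C^{k,k'}$ reducible to a rotation for all $0\leq k'<k-1$.
\end{Proposition}

\begin{proof}
Constants depend only on $k$ and $\gamma$. Choose the representative $\xi=\phi+O(\epsilon)$ and write $G=R_\xi e^f$ with $\|f\|_k\leq C\epsilon$. Put $h_j=2^{-j}$ and $G^{(j)}=R_\xi e^{f_j}$, with $f_j$ as in \eqref{jack}. Then $|G^{(j+1)}-G^{(j)}|_{h_{j+1}}$ and $\|G-G^{(j)}\|_0$ are $O(\epsilon h_j^k)$. Let $\epsilon_j=K_0\epsilon h_j^k$ with $K_0$ large. Starting from $Z_0=Id$, we construct real analytic $Z_j$, homotopic to a constant, with $|Z_j|_{h_j}\leq2$ and
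$$
Z_j(\cdot+\alpha')G^{(j)}Z_j^{-1}=R_\xi e^{F_j},\qquad|F_j|_{h_j}\leq\epsilon_j .
$$

Let $c\sJ$ be the antisymmetric part of the mean of $F_j$. Solve
$$
R_\xi^{-1}Y(\cdot+\alpha')R_\xi-Y=-F_j+c\sJ
$$
by Fourier series. The divisors are comparable to $\|m\alpha'\|_\T$ with $m\neq0$, and to $\|m\alpha'\pm\xi\|_\T$. In each of these three families, the points with $|m|\leq M$ are $\gamma/\Psi(2M)$-separated from each other and from $0$. So the sum of the inverse squares of these divisors is at most $C\Psi(M)^2$. The Cauchy--Schwarz inequality and Parseval's identity give
$$
|Y|_{h_{j+1}}\leq\delta_j:=C\Psi(2^j)\epsilon_j .
$$
Since $k>1$, we have $\sum\delta_j\leq CK_0\epsilon$.

Put $Z_{j+1}=e^YZ_j$. Using $e^{Y+X}=e^Y(Id+X+O((|X|+|Y|)|X|))$ with $X=-F_j+c\sJ$, we get on the strip of width $h_{j+1}$
$$
Z_{j+1}(\cdot+\alpha')G^{(j+1)}Z_{j+1}^{-1}=R_\xi\exp\big(c\sJ+O(\delta_j\epsilon_j+\epsilon h_j^k)\big).
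$$
On $\T$ the same formula holds with $G$ in place of $G^{(j+1)}$. That cocycle has rotation number $\xi$, so $c=O(\delta_j\epsilon_j+\epsilon h_j^k)$. Taking first $K_0$ large and then $\epsilon$ small gives $|F_{j+1}|_{h_{j+1}}\leq\epsilon_{j+1}$ and closes the induction. Finally $\sum\delta_j2^{jk'}<\infty$ for $k'<k-1$, so $Z_j$ converges in $C^{k'}$ by Cauchy's estimates.
\end{proof}

\subsection{Proof of Theorem \ref{red}}
We begin with (1)$\Rightarrow$(3). By Proposition \ref{zero} we may work in Case II. Then $\cZ=\emptyset$, and $t$ is a constant in $(-2,2)$.

\smallskip
\textbf{First step: the second return map.} By \eqref{interp}, the matrix
$$
T'(\theta)=B(\theta+q'\alpha)A_{q'}^U(\theta)B(\theta)^{-1}
$$
has rows $v_{q'}(\theta+q\alpha)T(\theta)$ and $v_{q'}(\theta)$. Write $v_{q'}[0]=(b,a)$. Since the normalized limits of $w_q$, $w_{q'}$ and $w_{q-q'}$ are all $1$,
$$
T'[x]=a\,Id+b\,\sS(t)+o(|a|+|b|)
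$$
locally uniformly on $\C$. Now $\det T'=w_q(\cdot+q'\alpha)/w_q\to1$, while $\det(a\,Id+b\,\sS(t))=a^2+tab+b^2$ is a positive definite form. So $a$ and $b$ are bounded. Along a subsequence, $T'[x]$ converges to a constant matrix of $SL(2,\R)$ that commutes with $\sS(t)$.

We may assume that $w_q[0]$ has a fixed sign. Choose a real matrix $P$ whose determinant is this sign and such that $P\sS(t)P^{-1}$ is a rotation. Then $P$ also conjugates the limit of $T'$ to a rotation. For real $\theta$ near $\theta_*$, put $\hat B=|w_q|^{-1/2}PB\in SL(2,\R)$.

\smallskip
\textbf{Second step: return to the potential $V$.} From now on we use the variable $x$ defined by $\theta=\theta_*+b_{n-1}x$. As $\frac12<q|b_{n-1}|<1$, the convergence statements above are unaffected. Translations by $q'\alpha$ and $q\alpha$ become translations by $1$ and $-\alpha_n$.

Let $W_j(x)=(V-U)(\theta+j\alpha)$. By interpolation,
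$$
\|W_j\|_{C^k(\R)}\leq C\big(\|V-U\|_0+q^{-k}\|V-U\|_k\big)\leq C(\eps+q^{-k}\ln q)\leq C\eta .
$$
On a compact interval $I$, the $C^k$ norm of $Q_j$ is bounded by a constant times the area integral of $\|Q_j\|$ over a complex neighborhood of $I$. Lemma \ref{small} thus gives
\begin{equation}\label{tail}
\sum_{j<q}\|W_jQ_j\|_{C^k(I)}\to0 .
\end{equation}
By \eqref{pert}, there are $\phi'$ and $\phi''$ such that, in $C^k$ on compact intervals,
$$
G'(x):=\hat B(\theta+q'\alpha)A_{q'}(\theta)\hat B(\theta)^{-1}\to R_{\phi'},\qquad\hat B(\theta+q\alpha)A_q(\theta)\hat B(\theta)^{-1}\to R_{\phi''}.
$$

\smallskip
\textbf{Third step: normalization.} Write $R_{-\phi'(x+1)}G'(x)R_{\phi'x}=e^{f(x)}$, with $f\to0$ in $C^k([-2,2])$. Let $\chi$ be smooth, equal to $0$ for $x\leq\frac14$ and to $1$ for $x\geq\frac34$. On $[-\frac14,\frac54]$ put
$$
Z(x)=e^{-\chi(x)f(x-1)}R_{-\phi'x}\hat B(\theta).
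$$
For $|x|\leq\frac14$ we have
\begin{equation}\label{norm}
Z(x+1)A_{q'}(\theta)Z(x)^{-1}=Id .
\end{equation}
Extend $Z$ to a $C^k$ map $\R\to SL(2,\R)$ by requiring \eqref{norm} for all $x$. Then $Z\hat B^{-1}\to R_{-\phi'x}$ in $C^k([-1,1])$. Define
$$
G(x)=Z(x-\alpha_n)A_q(\theta)Z(x)^{-1}.
$$
By \eqref{norm} and the cocycle identity, $G$ is $1$-periodic. Moreover $\|G-R_{\phi''+\alpha_n\phi'}\|_k\to0$.

\smallskip
\textbf{Fourth step: the rotation number of $(-\alpha_n,G)$.} Choose a continuous lift $\tilde Z$ of the projective action of $Z$. Lifting \eqref{norm}, we see that $\tilde Z(x+1)\tilde A_{q'}(\theta)\tilde Z(x)^{-1}$ is the translation by an integer $m$ independent of $x$. We claim that
\begin{equation}\label{label}
m=q'\varrho+O(1).
\end{equation}
The displacement of a lift is independent of the point, and additive under composition, up to an error of $1$. By Sturm oscillation theory, the displacement of $\tilde A^U_{q'}(\theta_*)$ is $\cN_{q'}(\theta_*)+O(1)$. This equals $q'\varrho+O(1)$ by (d), because $w_{q'}$ has no zeros in $[\theta_*,\theta_*+1/q]$. Applying \eqref{pert} and \eqref{tail} along the path $sW$, $0\leq s\leq1$, shows that the same holds for $\tilde A_{q'}(\theta_*)$. Finally $B$ maps the line $\R e_2$ to the fixed line $\R e_1$. So the direction of $Z(x)e_2$ turns by a bounded amount as $x$ runs over $[0,1]$. This proves \eqref{label}.

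The lift $\tilde G(x)=\tilde Z(x-\alpha_n)\tilde A_q(\theta)\tilde Z(x)^{-1}$ is $1$-periodic. Let $\xi$ be its translation number. For $M\geq1$ and $M'=\lceil M\alpha_n\rceil$,
$$
\tilde G_M(0)+mM'=\tilde Z(M'-M\alpha_n)\,\tilde A_{Mq+M'q'}(\theta_*)\,\tilde Z(0)^{-1}.
$$
Divide by $M$ and let $M\to\infty$. This gives $\xi+m\alpha_n=(q+\alpha_nq')\varrho$, that is,
$$
\xi=\xi_n+(\lfloor q'\varrho\rfloor-m)\alpha_n .
$$
By \eqref{label} and (R2), $\xi\in\DC_{-\alpha_n}(\gamma')$ with $\gamma'>0$ independent of $n$. Since $n\in\mathcal D$, we may also assume $-\alpha_n\in\DC(\gamma')$.

\smallskip
\textbf{Fifth step: conclusion.} Fix a large $n$ and $k'<k-1$. Proposition \ref{kam} gives a $1$-periodic $C^{k'}$ map $Z'$ that conjugates $(-\alpha_n,G)$ to a constant rotation. Define $Y$ on $\R$ by $Y(\theta_*+b_{n-1}x)=Z'(x)Z(x)$. The pairs $(j,p)\in\Z^2$ for which $Y(\theta+j\alpha-p)A_j(\theta)Y(\theta)^{-1}$ is a constant rotation form a group. This group contains the basis $(q_{n-1},p_{n-1})$, $(q_n,p_n)$, so it is all of $\Z^2$. In particular
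$$
Y(\theta+1)=R_{\phi_1}Y(\theta),\qquad Y(\theta+\alpha)A(\theta)Y(\theta)^{-1}=R_{\phi_2}.
$$
The map $R_{-\phi_1\theta}Y(\theta)$ is $1$-periodic and conjugates $(\alpha,A)$ to $R_{\phi_2-\phi_1\alpha}$. This proves (1)$\Rightarrow$(3).

\smallskip
The implication (3)$\Rightarrow$(2) holds with $s=0$. Assume (2). For $0<\delta\leq1$ we have $\Gamma(\delta):=\sum_{m\geq0}e^{-\delta m}\|A_m\|_0\leq C\delta^{-s-1}$. Expand the transfer matrices at $E+i\eta$ in powers of $\eta$. The corresponding sum at $E+i\eta$ is then at most $\sum_{j\geq0}\eta^j\Gamma(\delta)^{j+1}$, which is finite if $\eta\Gamma(\delta)<1$. Hence $L(E+i\eta)\leq C\eta^{1/(s+1)}$ for small $\eta$, and $1/(s+1)>1/k$. This proves (2)$\Rightarrow$(1). \qed

\section{Spectral application: dimension of the singular spectrum}

We use two known results. Both hold for every irrational $\alpha$ and every continuous $V$.

\begin{Theorem}[\cite{GP,Si0}]\label{gp}
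Let $\mathcal B$ be the set of real $E$ for which $\sup_{m,\theta}\|A_m(\theta)\|<\infty$. For every $\theta$, the restriction of $\mu_\theta$ to $\mathcal B$ is absolutely continuous.
\end{Theorem}

\begin{Theorem}[\cite{JL2,Si}]\label{pos}
For almost every $\theta$, the restriction of $\mu_\theta$ to $\{L>0\}$ is carried by a set of Hausdorff dimension zero.
\end{Theorem}

\subsection{Proof of Theorem \ref{main}}
Let
$$
\mathcal S=\Big\{E:\ \limsup_{\eta\to0^+}\frac{N(E+\eta)-N(E-\eta)}{\eta^\beta}=\infty\ \text{ for every }\beta>1/k\Big\}.
$$
Since $dN$ is a finite measure, Vitali's covering lemma shows that $\mathcal S$ has zero $\beta$-dimensional Hausdorff measure for every $\beta>1/k$. Thus $\dim_H\mathcal S\leq1/k$.

Let $\mathcal E=\{E:\varrho(E)\notin\mathcal R_\alpha\}$. Since $N$ is continuous, the map $\varrho$ sends $dN$ to Lebesgue measure on $[0,1]$. Hence $\int\mu_\theta(\mathcal E)\,d\theta=dN(\mathcal E)=0$, and $\mu_\theta(\mathcal E)=0$ for almost every $\theta$.

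Suppose that $L(E)=0$ and $E\notin\mathcal S\cup\mathcal E$. For some $\beta\in(1/k,1)$ we have $N(E+\eta)-N(E-\eta)\leq C\eta^\beta$ for all $\eta>0$. Splitting the integral in \eqref{thou} dyadically gives $L(E+i\eta)\leq C\eta^\beta$. By Theorem \ref{red}, $E\in\mathcal B$. We have shown that
\begin{equation}\label{cover}
\{L=0\}\subset\mathcal B\cup\mathcal S\cup\mathcal E .
\end{equation}
By Theorems \ref{gp} and \ref{pos}, for almost every $\theta$ the singular part of $\mu_\theta$ is carried by the union of $\mathcal S$ and a set of dimension zero. If $V\in C^\infty$, intersect these carriers over $k=2,3,\dots$. \qed

\subsection{Proof of Corollary \ref{cor}}
In (1) we have $\mathcal S\cap I=\emptyset$, so \eqref{cover} gives $\Sigma\cap I\subset\mathcal B\cup\mathcal E$. Now apply Theorem \ref{gp}.

In (2), let $\nu$ be the spectral measure of $\varphi$. Integrating $|\hat\nu(t)|^2$ against $T^{-1}(1-|t|/T)_+$ gives $(\nu\otimes\nu)\{|E-E'|\leq1/T\}=O(T^{-\beta})$. So $\nu$ has finite $s$-energy for every $s<\beta$, and it vanishes on sets of Hausdorff dimension less than $\beta$. Since $\nu\ll\mu_\theta$, Theorem \ref{main} shows that $\nu$ has no singular part. \qed

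\medskip
On $\{L=0\}$ the carrier $\mathcal S$ does not depend on the phase. By \eqref{cover}, it also carries the singular part of the restriction of $dN$ to $\{L=0\}$. The large partial quotients in (A1) were used only to prove that $\omega=0$. Frequencies of bounded type do not satisfy (A1), and the argument does not cover them.

\end{document}
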